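\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,url}
\newtheorem{thr}{Theorem}[section]
\newtheorem{lem}[thr]{Lemma}

\theoremstyle{definition}
\newtheorem{prob}[thr]{Problem}
\newtheorem{defn}[thr]{Definition}

\numberwithin{equation}{section}

\def\M{{\mathcal M}}
\def\LL{{\mathcal L}}
\def\PP{{\mathcal P}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\ep{{\varepsilon}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{The approximation threshold of column subset selection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The \textit{column subset selection} problem asks for $k$ columns of a matrix whose span is closest to that matrix in the Frobenius norm. Volume sampling solves it within the factor $\sqrt{k+1}$. We show that the factor $\sqrt{k+1-k^\ep}$ is NP-hard to achieve for every $\ep\in(0,1)$. Under the Gap Exponential Time Hypothesis, the factor $\sqrt{k+1-j(k)}$ can be achieved in polynomial time if and only if $j$ is bounded. If an algorithm may select $\beta k$ columns, where $\beta>1$ is fixed, the threshold of NP-hardness is exactly $\sqrt{\beta/(\beta-1)}$. For the spectral norm and matrices with $c$ columns, the factor $\sqrt{c-c^\ep}$ is NP-hard to achieve.
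\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a real $r\times c$ matrix. We write $\|M\|$ for its Frobenius norm and $M_S$ for the submatrix formed by the columns with indexes in $S$. For a subspace $\mathcal U\subseteq\R^r$, let $\dist(M,\mathcal U)$ be the least value of $\|M-Y\|$ over the matrices $Y$ whose columns lie in $\mathcal U$. The \textit{column subset selection} problem (CSSP) asks for a set $S$ attaining
$$\delta_k(M)=\min_{|S|\leqslant k}\dist(M,\spn M_S).$$
An algorithm has \textit{factor} $\gamma$ if the span of the columns it selects is always at distance at most $\gamma\,\delta_k(M)$ from $M$.

The standard guarantees for CSSP compare the selected columns with a best approximation $M_{(k)}$ of rank at most $k$. Deshpande, Rademacher, Vempala, and Wang~(\cite{DRVW}) showed by \textit{volume sampling} that some $k$ columns have error at most $\sqrt{k+1}\,\|M-M_{(k)}\|$, and Deshpande and Rademacher~(\cite{DR}) found such columns in deterministic polynomial time. More generally, Guruswami and Sinop~(\cite{GS}) proved that, for $s\geqslant k$, one can find in polynomial time a set $S$ of at most $s$ columns with
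\begin{equation}\label{eqGS}
\dist(M,\spn M_S)\leqslant\sqrt{\frac{s+1}{s+1-k}}\;\|M-M_{(k)}\|.
\end{equation}
The constant $\sqrt{k+1}$ is sharp in this comparison. However, the examples that show this are matrices with no good subset at all, so they leave open whether a good subset can be found when one exists.

The known hardness results are far from these guarantees. Shitov~(\cite{Shi}) proved that the exact problem is NP-complete. \c{C}ivril~(\cite{Civ}) ruled out a polynomial time approximation scheme under the Unique Games conjecture, a proof of which was recently announced in~\cite{OAI}. These are the two results on the Frobenius residual listed by Ipsen and Saibaba~(\cite{IS}), who prove hardness for many other selection criteria; their table has no entry for the spectral residual. Strong inapproximability is known when the selection must obey a partition constraint, both for CSSP~(\cite{BMPVW}) and for the related problems of A- and E-optimal design~(\cite{BX}). For CSSP itself, we know of no earlier result excluding even the factor $2$.

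\section{The results}

We show that the factors given by volume sampling are essentially the best that an efficient algorithm can achieve. We work in the Turing model and denote by $L$ the bit length of the input. Our lower bounds apply to the following problem, which any algorithm with factor $\gamma$ solves.

\begin{prob}\label{probgap} (GAP COLUMN SUBSET SELECTION with factor $\gamma$.)

\noindent Given: A matrix $M\in\Q^{r\times c}$, a positive integer $k\leqslant c$, and a rational $\tau>0$.

\noindent Task: Distinguish the case $\delta_k(M)\leqslant\tau$ from the case $\delta_k(M)>\gamma\tau$.
\end{prob}

\begin{thr}\label{thrmain}
For every fixed $\ep\in(0,1)$, Problem~\ref{probgap} with $\gamma=\sqrt{k+1-k^\ep}$ is NP-hard.
\end{thr}

The proof is elementary and does not use the PCP theorem. Something must be subtracted from $k+1$, as the following simple observation shows.

\begin{lem}\label{lemupper}
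For integers $0\leqslant j\leqslant k$, the factor $\sqrt{k+1-j}$ can be achieved in time $c^jL^{O(1)}$.
\end{lem}

\begin{proof}
For every set $T$ of $j$ columns, project $M$ onto the orthogonal complement of $\spn M_T$, and select $k-j$ further columns by applying the algorithm of~\cite{DR} to the projected matrix. Return the best result. If $T$ is part of an optimal set, then the projected matrix is within $\delta_k(M)$ of a matrix of rank at most $k-j$, which gives the bound.
\end{proof}

Hence $k^\ep$ in Theorem~\ref{thrmain} cannot be replaced by $k^{o(1)}$ unless all of NP can be solved in time $2^{L^{o(1)}}$. The remaining range is settled under the Gap Exponential Time Hypothesis (Gap-ETH), which we state in Section~\ref{secETH}. It turns out that the exponent in Lemma~\ref{lemupper} has the right order, however large $k$ is compared with $j$.

\begin{thr}\label{thrETH}
Assume Gap-ETH. There are constants $\alpha>0$ and $j_0$ such that, for any fixed integers $k\geqslant j\geqslant j_0$, Problem~\ref{probgap} with this $k$ and $\gamma=\sqrt{k+1-j}$ cannot be solved in time $O(L^{\alpha j})$. Consequently, for an integer function $0\leqslant j(k)\leqslant k$, the factor $\sqrt{k+1-j(k)}$ can be achieved in polynomial time if and only if $j$ is bounded.
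\end{thr}

Now allow an algorithm to select $\lfloor\beta k\rfloor$ columns, while it still competes with the best $k$ columns. By~\eqref{eqGS}, it can achieve the factor $\sqrt{\beta/(\beta-1)}$. This constant is optimal.

\begin{thr}\label{throver}
Fix $\beta>1$ and $1\leqslant\gamma<\sqrt{\beta/(\beta-1)}$. Given $M,k,\tau$, it is NP-hard to distinguish the case $\delta_k(M)\leqslant\tau$ from the case $\delta_{\lfloor\beta k\rfloor}(M)>\gamma\tau$.
\end{thr}

The paper~\cite{Shi} ends with the prediction that CSSP is NP-hard in the spectral norm too. We confirm this in a strong form.

\begin{thr}\label{thrspec}
Let $\delta_k$ be defined with the spectral norm. For every fixed $\ep\in(0,1)$, Problem~\ref{probgap} with $\gamma=\sqrt{c-c^\ep}$ is NP-hard, even when $k\leqslant c^\ep$.
\end{thr}

For comparison, \eqref{eqGS} gives the factor $\sqrt{(k+1)c}$ in the spectral norm, which is $O(c^{(1+\ep)/2})$ on these instances.

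Section~\ref{secred} describes the matrix used in all our reductions. Section~\ref{secone} applies it to a problem on linear equations, whose hardness is proved in Sections~\ref{sectwo} and~\ref{secETH}. Section~\ref{secover} contains the proof of Theorem~\ref{throver}.

\section{The reduction}\label{secred}

We start with a matrix $B$ which is close to a subspace $\mathcal U$ but much farther from the span of any few of its own columns. We then add auxiliary columns, whose combinations can produce $\mathcal U$ only if certain exact cancellations occur. As in~\cite{Shi}, different requirements are separated by different powers of a small parameter $t$.

In Sections~\ref{secred}--\ref{secETH}, the norm of matrices may be any Schatten $p$-norm with $1\leqslant p\leqslant\infty$, that is, the $\ell_p$ norm of the singular values. This includes the Frobenius and spectral norms.

Let $F,Z,H$ be rational matrices with $n$ columns each, where $F$ has $f\geqslant0$ rows and rank $f$. Let $B$ be a rational matrix with as many rows as $H$. We define
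$$
\M=\left(\begin{array}{c|c}
t^{-1}F&O\\\hline
tZ&O\\\hline
t^2H&B
\end{array}\right),\qquad
R=\begin{pmatrix}F\\Z\end{pmatrix},\qquad
\LL(S)=H_S(\ker R_S),
$$
where $S\subseteq\{1,\ldots,n\}$. For $s\geqslant f$, we set
\begin{equation}\label{eqmu}
\mu_s=\min\left\{\dist\left(B,\LL(S)+\spn B_T\right):\ |S|+|T|\leqslant s,\ \rk F_S=f\right\}.
\end{equation}

\begin{lem}\label{lemred}
Given $F,Z,H,B$ and a rational $\xi\in(0,1]$, one can compute in polynomial time a rational $t>0$ such that $|\delta_s(\M)-\mu_s|\leqslant\xi$ for all $s\geqslant f$.
\end{lem}

\begin{proof}
The product of the squares of the non-zero singular values of an integer matrix $Y$ is a positive integer, since up to sign it is a coefficient of the characteristic polynomial of $Y^\top Y$. If $Y$ has at most $n$ columns, its non-zero singular values are therefore at least $(1+\|Y\|)^{-n}$. After clearing denominators, we can thus compute an integer $K\geqslant2$ of polynomial bit length which bounds the norms of $F,Z,H,B$ and of all the pseudoinverses $F_S^+$, $R_S^+$. We take $t=\xi/(4K^3)$.

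Let $S,T$ attain the minimum in~\eqref{eqmu}, and let $C$ be the left block column of $\M$. The top block of $C-C_SF_S^+F$ vanishes, so the norm of this matrix is at most $(t+t^2)(K+K^3)\leqslant\xi$. The span of the columns of $\M$ given by $S$ and $T$ contains $(0,0,w)$ for all $w\in\LL(S)+\spn B_T$, so it approximates the right block column with error at most $\mu_s$. Hence $\delta_s(\M)\leqslant\mu_s+\xi\leqslant2K$.

Conversely, let sets $S$ and $T$ of left and right columns attain $\delta=\delta_s(\M)$. If $\rk F_S<f$, take a unit vector $y$ with $y^\top F_S=0$. Then $(y,0,0)$ is orthogonal to the selected columns, and $\delta\geqslant t^{-1}\|y^\top F\|\geqslant(tK)^{-1}>2K$, a contradiction. So $\rk F_S=f$.

Considering the right block column, we find matrices $X,Y$ with
$$\left\|\begin{pmatrix}t^{-1}F_SX\\ tZ_SX\\ t^2H_SX+B_TY-B\end{pmatrix}\right\|\leqslant\delta.$$
In particular, $\|R_SX\|\leqslant\delta/t$, so $X_1=R_S^+R_SX$ satisfies $\|t^2H_SX_1\|\leqslant tK^2\delta\leqslant\xi$. The columns of $X-X_1$ lie in $\ker R_S$, and therefore
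$$\mu_s\leqslant\|t^2H_S(X-X_1)+B_TY-B\|\leqslant\delta+\xi.\qedhere$$
\end{proof}

\section{The proof. Part one}\label{secone}

The proof of Lemma~\ref{lemupper} shows that any $j$ columns of an optimal set are enough to get the factor $\sqrt{k+1-j}$. So we need a problem in which even a small part of a solution is hard to find. We use a variant of the maximum feasible subsystem problem; see~\cite{AK, FR} for the hardness of its usual version.

\begin{defn}\label{defsys}
Let $g<j\leqslant k$. A \textit{$(j,k)$-system} consists of vectors $G_1,\ldots,G_k$ in $\Q^g$, any $j$ of which span $\Q^g$, and non-empty finite sets $\Omega_1,\ldots,\Omega_k\subset\Q^m$ given as lists. A matrix $X\in\Q^{m\times g}$ \textit{satisfies} an index $a$ if $XG_a\in\Omega_a$. The system is \textit{solvable} if some $X$ satisfies all $k$ indexes, and \textit{frustrated} if no $X$ satisfies $j$ indexes.
\end{defn}

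We first extend the vectors $G_a$ by generic coordinates. The way we choose them is due to Gabizon and Raz~(\cite{GR}).

\begin{lem}\label{lemgen}
Given a $(j,k)$-system, one can compute in polynomial time vectors $F_a\in\Q^{j-1}$ and $E_a\in\Q^{k+1-j}$ such that

\noindent (1) the first $g$ coordinates of $F_a$ form $G_a$,

\noindent (2) the $k$ vectors $(F_a,E_a)$ are a basis of $\Q^k$,

\noindent (3) if the system is frustrated, then any $j$ vectors $(F_a,z_a)$ with distinct indexes $a$ and with $z_a\in\Omega_a$ are linearly independent.
\end{lem}

\begin{proof}
Consider a family of vectors $G_a$, or of vectors $(G_a,z_a)$, with distinct indexes. We view the linear dependencies of the family as a subspace of $\Q^k$. By Cramer's rule, we can compute an integer $h$ of polynomial bit length such that each of these subspaces has an integer basis with entries at most $h$ in absolute value. Put $\theta=(k^2h)^k+1$, and let $\Gamma_u$ be the $u\times k$ matrix with entries $\theta^{ia}$, where $1\leqslant i\leqslant u$ and $1\leqslant a\leqslant k$.

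We claim that $\Gamma_u$ is injective on any such subspace of dimension $u$. Let the columns of $Y$ be a basis as above, and set $P_l(y)=\sum_aY_{al}y^a$. Then $\det(\Gamma_uY)$ is the value at $\theta$ of the integer polynomial $\det(P_l(y^i))_{i,l}$, whose coefficients are at most $u!(kh)^u<\theta$ in absolute value. This polynomial is non-zero. Indeed, a change of basis multiplies it by a non-zero constant and makes the degrees of the $P_l$ strictly increasing, and then the diagonal term of the determinant has larger degree than every other term. A non-zero integer root must divide the lowest non-zero coefficient, so $\theta$ is not a root. The claim follows.

Append $\Gamma_{k-g}$ below the matrix $(G_1|\ldots|G_k)$, and split the $a$th column of the result as $(F_a,E_a)$. Then (1) is clear, and (2) is the claim with $u=k-g$. In (3), the $j$ vectors $(G_a,z_a)$ have rank greater than $g$, since otherwise some $X$ would give $z_a=XG_a$ for all of them. So their dependencies form a space of dimension $u\leqslant j-1-g$. The rows of $\Gamma_u$ are among the rows of $(F_1|\ldots|F_k)$, and the claim gives (3).
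\end{proof}

We denote by $\sigma_d(B)$ the $d$th largest singular value of $B$.

\begin{lem}\label{lemtrans}
Suppose we are given a $(j,k)$-system, a rational $\xi\in(0,1]$, and rational matrices $B,U$ with equally many rows, where $U$ has $d=k+1-j$ columns. In polynomial time, one can construct a matrix $\M$, having $\sum_a|\Omega_a|$ more columns than $B$, such that

\noindent (1) if the system is solvable, then $\delta_k(\M)\leqslant\dist(B,\spn U)+\xi$,

\noindent (2) if the system is frustrated, then $\delta_k(\M)\geqslant\min\{\delta_d(B),\sigma_d(B)\}-\xi$.
\end{lem}

\begin{proof}
We index the columns of $F,Z,H$ by the pairs $(a,z)$ with $z\in\Omega_a$, and we let these columns be $F_a$, $z$, $UE_a$, respectively. The matrix $F$ has $f=j-1$ rows and rank $f$, so by Lemma~\ref{lemred} it suffices to estimate $\mu_k$.

If $X$ satisfies all the indexes, let $S$ consist of the $k$ pairs $(a,XG_a)$. The rows of $Z_S$ are combinations of the rows of $F_S$, so $\ker R_S=\ker F_S$. By Lemma~\ref{lemgen}(2), we have $\rk F_S=f$, and $(E_1|\ldots|E_k)$ maps $\ker F_S$ onto $\R^d$. Thus $\LL(S)=\spn U$, which gives (1).

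Now let the system be frustrated, and let $|S|+|T|\leqslant k$ and $\rk F_S=f$. If $|S|=f$, then $\LL(S)=0$ and $|T|\leqslant d$, so the distance in~\eqref{eqmu} is at least $\delta_d(B)$. If $|S|>f$, then $\rk R_S>f$. This follows from Lemma~\ref{lemgen}(3) when the pairs in $S$ have distinct first entries; otherwise the difference of two columns of $R_S$ is a non-zero vector whose $F$-part is zero. Therefore
$$\dim\left(\LL(S)+\spn B_T\right)\leqslant|S|-f-1+|T|\leqslant d-1,$$
and the distance in~\eqref{eqmu} is at least $\sigma_d(B)$.
\end{proof}

For $B$ we take a nearly flat simplex, the example used in~\cite{DRVW} to show that $\sqrt{k+1}$ is sharp in the comparison with $M_{(k)}$.

\begin{lem}\label{lemgap}
Given a $(j,k)$-system, one can compute $\M$ and $\tau$ in polynomial time so that $\delta_k(\M)\leqslant\tau$ if the system is solvable, and $\delta_k(\M)>\tau\sqrt{k+1-j}$ if it is frustrated.
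\end{lem}

\begin{proof}
Put $d=k+1-j$ and $\Lambda=2(d+1)$. Let $P$ be the square matrix of order $d+1$ with all entries $1/(d+1)$, and set $B=\Lambda(I-P)+P$. Let the columns of $U$ be a basis of $\ker P$. Then $\dist(B,\spn U)=\|P\|=1$ and $\sigma_d(B)=\Lambda$.

The distance from a column of $B$ to the span of the others is the reciprocal of the length of the corresponding row of $B^{-1}=\Lambda^{-1}(I-P)+P$. Hence
$$\delta_d(B)^2=\frac{d+1}{1+d\Lambda^{-2}}\geqslant d+\frac34.$$
We apply Lemma~\ref{lemtrans} with $\xi=1/(10d)$ and set $\tau=1+\xi$. This suffices because
\begin{equation}\label{eqslack}
\left(\xi+(1+\xi)\sqrt d\right)^2\leqslant d(1+2\xi)^2=d+\frac25+\frac1{25d}<d+\frac34.\qedhere
\end{equation}
\end{proof}

\section{The proof. Part two}\label{sectwo}

We reduce from the NP-complete \textit{partition} problem~(\cite{Karp}): given a vector $w=(w_1,\ldots,w_n)$ of positive integers, $n\geqslant2$, decide whether $\sum x_iw_i=0$ for some signs $x_i=\pm1$. We encode the signs by the values of a linear form and of its square, an idea familiar from proof checking~(\cite{ALMSS}). The evaluation points come from a substitution of the kind used in identity testing~(\cite{KS}).

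Set
$$N=4n^4+1,\qquad e_i=i+i^2N+i^3N^2+i^4N^3,\qquad j=4e_n+1,$$
so that $j=O(n^{16})$. Let $k\geqslant j$, and choose a prime $p$ with $k\leqslant p\leqslant2k$. For $a=1,\ldots,k$, let $v_a\in\{0,\ldots,p-1\}^n$ be the point whose $i$th coordinate is congruent to $a^{e_i}$ modulo $p$.

\begin{lem}\label{lemhit}
A non-zero polynomial in $\Q[y_1,\ldots,y_n]$ of degree at most four vanishes at $v_a$ for fewer than $j$ indexes $a$.
\end{lem}

\begin{proof}
We may assume that the coefficients are coprime integers, so the polynomial is non-zero modulo $p$. Put $e_0=0$. The base $N$ digits of a sum of four numbers $e_i$ are the first four power sums of their subscripts, and these determine the multiset of subscripts by Newton's identities. So the substitution $y_i=y^{e_i}$ sends distinct monomials of degree at most four to distinct powers of $y$. It produces a non-zero polynomial over $\mathbb F_p$ of degree less than $j$, and every index in question is a root. The indexes are distinct modulo $p$, so the result follows.
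\end{proof}

\begin{lem}\label{lempart}
In time polynomial in $k$ and the bit length of $w$, one can construct a $(j,k)$-system which is solvable if $w$ admits a partition, and frustrated otherwise.
\end{lem}

\begin{proof}
Let $\PP$ be the rational vector space spanned by the linear forms in $y_1,\ldots,y_n$ and by those quadratic forms which vanish at $w$ and contain no terms $y_i^2$. Its dimension $g$ is at most $n^2<j$. Let $G_a$ be the vector of values of a fixed basis of $\PP$ at $v_a$. By Lemma~\ref{lemhit}, any $j$ of these vectors span $\Q^g$. The form
$$Q=y_1^2+\ldots+y_n^2-\frac{w_1^2+\ldots+w_n^2}{w_1w_2}\,y_1y_2$$
vanishes at $w$, and we define
$$\Omega_a=\left\{\left(z,\,z^2-Q(v_a)\right):\ z\in\mathbb Z,\ |z|\leqslant np\right\}.$$
A matrix $X\in\Q^{2\times g}$ corresponds to a pair $P_1,P_2\in\PP$ with $XG_a=(P_1(v_a),P_2(v_a))$.

If signs $x_i$ give a partition, then $P_1=\sum x_iy_i$ and $P_2=P_1^2-Q$ belong to $\PP$ and satisfy every index. Conversely, suppose that $P_1,P_2\in\PP$ satisfy $j$ indexes. By Lemma~\ref{lemhit}, we have the identity $P_1^2=Q+P_2$. Thus $P_1$ has degree at most one, so it is a linear form $\sum x_iy_i$, and $P_2$ is a quadratic form. Comparing the coefficients of $y_i^2$ gives $x_i^2=1$, and evaluating at $w$ gives $\sum x_iw_i=0$.
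\end{proof}

\begin{proof}[Proof of Theorem~\ref{thrmain}]
Apply Lemmas~\ref{lempart} and~\ref{lemgap} with $k=j^{\lceil1/\ep\rceil}$. This number is polynomial in $n$, and $k+1-j\geqslant k+1-k^\ep$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thrspec}]
Apply Lemma~\ref{lempart} with $k=j$, so that $d=1$ in Lemma~\ref{lemtrans}. Put $c_0=\sum_a|\Omega_a|$ and $b=(c_0+2)^{\lceil1/\ep\rceil}$. Let $u_0,\ldots,u_b$ be the standard basis of $\R^{b+1}$. As in the spectral example of~\cite{BDM}, we let $B$ have the columns $bu_0+u_i$ for $i=1,\ldots,b$, and we take $U=u_0$.

In the spectral norm, $\dist(B,\spn U)=1$ and $\sigma_1(B)\geqslant b$. The unit vector $(u_0-bu_i)/\sqrt{1+b^2}$ is orthogonal to the $i$th column, and its inner product with every other column is $b/\sqrt{1+b^2}$. Hence
$$\delta_1(B)^2\geqslant\frac{(b-1)b^2}{1+b^2}\geqslant(b-2)+\frac34.$$
We use Lemma~\ref{lemtrans} with $\xi=1/(10(b-2))$ and set $\tau=1+\xi$. The inequality~\eqref{eqslack}, with $b-2$ in place of $d$, gives the gap $\sqrt{b-2}$. Finally, $\M$ has $c=b+c_0$ columns, so $k\leqslant c_0+2\leqslant c^\ep$ and $b-2\geqslant c-c^\ep$.
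\end{proof}

\section{The proof. Part three}\label{secETH}

We use Gap-ETH~(\cite{Din, MR}) in the following form. \textit{There are $\kappa,\eta>0$ and a positive integer $\Delta$ such that no algorithm running in time $O(2^{\kappa n})$ can do the following. Given a CNF formula with $n$ variables, at most three literals in each clause, and at most $\Delta$ occurrences of each variable, distinguish the case when it is satisfiable from the case when every assignment falsifies at least $\eta n$ clauses.} The hypothesis is often stated for formulas with $O(n)$ clauses; the linear size reduction of~\cite{PY} then bounds the occurrences.

We need systems in which $j$ does not grow with $k$. As in the reduction to the clique problem in~\cite{CCK}, each index will be responsible for a small set of clauses. The Chinese remainder theorem will let it read most variables of these clauses from a single integer.

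Fix an integer $A$ so large that
\begin{equation}\label{eqA}
A^2>8\Delta\qquad\text{and}\qquad2\Delta e^{-A}+3\Delta\cdot\frac{4\Delta}{A^2}\,(2+4\Delta A)<\eta.
\end{equation}

\begin{lem}\label{lemETH}
Fix integers $g\geqslant1$ and $k\geqslant q=A^3g$. Given a formula as above, one can in time $O(2^{7n/g})$ either conclude that it is unsatisfiable or construct a $(q,k)$-system. This system is solvable if the formula is satisfiable, and frustrated if every assignment falsifies at least $\eta n$ clauses.
\end{lem}

\begin{proof}
Put $D=A^2g$ and $\varphi=4\Delta/D$, so that $g\varphi=4\Delta/A^2$ and $q\varphi=4\Delta A$. We assume that $n$ is large in terms of $k$ and $\Delta$; the implied constants may depend on these numbers.

\textit{Step 1. The clauses of an index.} There are at most $\Delta n$ clauses. Split them into parts of size at most $2\Delta n/D^k$, labeled by the tuples $\pi\in\{1,\ldots,D\}^k$. Let $C_a$ be the union of the parts with $\pi_a=1$, and let $V_a$ be the set of variables occurring in $C_a$. Then $|V_a|\leqslant6\Delta n/D$. The union of any $q$ of the sets $C_a$ misses at most $2\Delta n(1-1/D)^q\leqslant2\Delta ne^{-A}$ clauses.

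\textit{Step 2. The layout of the variables.} Put $N=2^{k+1}D$ and $b=\lceil2n/N\rceil$. Membership in $V_1,\ldots,V_k$ divides the variables into at most $2^k$ classes. Cut each class into \textit{groups} of size $b$ and at most one smaller group. This gives at most $N/2+2^k\leqslant N$ groups, and we add empty groups to have exactly $N$. A group \textit{belongs} to $a$ if it is non-empty and contained in $V_a$. These groups cover $V_a$, and their number is at most $|V_a|/b+2^k\leqslant\varphi N$.

A \textit{line} is any of the $N^g$ sequences $\ell=(\ell_1,\ldots,\ell_g)$ of groups, and its \textit{cells} are the pairs $(\ell,i)$ with $1\leqslant i\leqslant g$. Distribute the variables of each group among the $gN^{g-1}$ cells $(\ell,i)$ for which $\ell_i$ is that group. We do this so that each variable lies in exactly one cell, and each cell holds at most $h=\lceil b/(gN^{g-1})\rceil$ variables. Note that $gN^gh=2n+O(1)\leqslant3n$.

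We say that $a$ \textit{reads} the cell $(\ell,i)$, and the variables in it, if $i$ is the unique position for which $\ell_i$ belongs to $a$. The entries of a random line are independent and uniform, so the union bound shows that

\noindent (i) the fraction of lines in which $a$ reads a cell is at most $g\varphi$,

\noindent (ii) the cells $(\ell,i)$ which $a$ does not read although $\ell_i$ belongs to $a$ form a fraction at most $g\varphi^2$ of all cells, so $a$ reads all but at most $3ng\varphi^2$ variables of $V_a$.

\textit{Step 3. The system.} Assign to the lines distinct primes $p_\ell>2^h\geqslant k$. By Bertrand's postulate we can take $p_\ell\leqslant2^{h+N^g}$, and then their product $Q$ is $O(2^{3n/g})$. A residue modulo $p_\ell$ \textit{encodes} an assignment to any given cell of $\ell$: the $u$th variable of the cell gets the $u$th lowest binary digit of the least non-negative representative. Every assignment to the cell is encoded by some residue.

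Define $G_a\in\{0,\ldots,Q-1\}^g$ by the following congruences. Modulo $p_\ell$, it is the $i$th unit vector if $a$ reads $(\ell,i)$, and it is $(1,a,\ldots,a^{g-1})$ if $a$ reads no cell of $\ell$. An integer $z$ assigns values to all the variables read by $a$, each cell $(\ell,i)$ read by $a$ receiving the assignment encoded by $z\bmod p_\ell$. Let $\Omega_a$ consist of the integers $z\in[0,gQ^2]$ for which these values satisfy every clause all of whose variables are read by $a$. The construction takes time $Q^2n^{O(1)}=O(2^{7n/g})$.

Given a satisfying assignment, choose $X_i\in\{0,\ldots,Q-1\}$ so that, for every $\ell$, the residue $X_i\bmod p_\ell$ encodes its restriction to $(\ell,i)$. Then $X=(X_1,\ldots,X_g)$ satisfies all the indexes. In particular, if some $\Omega_a$ is empty, we conclude that the formula is unsatisfiable.

\textit{Step 4. Sets of $q$ indexes.} Let $S$ be a set of $q$ indexes. Call a line \textit{good} if at least $q/2$ indexes in $S$ read none of its cells. By (i), the fraction of the other lines is at most $2g\varphi<1$. For a good line $\ell$, some $g$ of the vectors $G_a$ with $a\in S$ form a non-singular Vandermonde matrix modulo $p_\ell$. Since good lines exist, the vectors $G_a$ with $a\in S$ span $\Q^g$, as Definition~\ref{defsys} requires.

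Suppose that a rational $X$ satisfies all the indexes in $S$. The numbers $XG_a$ with $a\in S$ are integers, so by Cramer's rule the denominators of $X$ are prime to $p_\ell$ for every good line $\ell$. Give each cell $(\ell,i)$ of a good line the assignment encoded by $X_i\bmod p_\ell$, and assign the other variables arbitrarily. If $a\in S$ reads such a cell, then $XG_a\equiv X_i\pmod{p_\ell}$, so our assignment agrees on this cell with the one given by $XG_a\in\Omega_a$.

Call a variable \textit{exceptional} if its line is not good, or if, for some $a\in S$, it lies in $V_a$ but is not read by $a$. There are at most $3n(2g\varphi+qg\varphi^2)$ such variables. If $a\in S$, then every clause in $C_a$ without exceptional variables is satisfied. So the number of falsified clauses is at most
$$2\Delta ne^{-A}+3\Delta n\,g\varphi\,(2+q\varphi),$$
which is less than $\eta n$ by~\eqref{eqA}.
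\end{proof}

\begin{proof}[Proof of Theorem~\ref{thrETH}]
Fix $k\geqslant j\geqslant A^3$, and put $g=\lfloor j/A^3\rfloor\geqslant j/(2A^3)$, so that $q\leqslant j$. Lemmas~\ref{lemETH} and~\ref{lemgap} reduce the Gap-ETH problem to Problem~\ref{probgap} with factor $\sqrt{k+1-q}\geqslant\sqrt{k+1-j}$. The running time and the length of the output are $O(2^{Cn/j})$, where $C$ depends only on $A$. For $\alpha=\kappa/C$ and $j\geqslant C/\kappa$, an algorithm with running time $O(L^{\alpha j})$ would therefore contradict Gap-ETH.

If $j(k)$ is unbounded, then any polynomial running time violates this lower bound for some fixed $k$. If $j(k)$ is bounded, Lemma~\ref{lemupper} applies.
\end{proof}

\section{The proof. Part four}\label{secover}

To prove Theorem~\ref{throver}, we need a matrix for which~\eqref{eqGS} is asymptotically sharp when $s\approx\beta k$. The example in~\cite{GS} gives the squared ratio $1+1/\beta$, which is not enough, so we use a random matrix. The tools are the usual resolvent computation behind the Marchenko--Pastur law and the concentration of spectral statistics, as in~\cite{GZ}. Let
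$$\psi(x)=\frac{\beta^2-x}{(\beta-1)^2}$$
be the tangent at $\beta$ to the convex function $x/(x-1)$ on $(1,\infty)$.

\begin{lem}\label{lemrand}
Fix $\beta>1$ and $\ep>0$. For every large $d$ and $b=d^3$, there is $Y\in\Q^{d\times b}$ such that
$$B_0=\begin{pmatrix}Y\\I_b\end{pmatrix}\qquad\text{satisfies}\qquad\delta_s(B_0)^2\geqslant b\left(\psi(s/d)-\ep\right)\quad\text{for all }s\geqslant0.$$
\end{lem}

\begin{proof}
Only the values $s\leqslant\beta^2d$ need attention. The columns of $B_0$ are always independent, so $\delta_s(B_0)$ is continuous in $Y$, and it suffices to find a real $Y$ for which the inequalities are strict. Let $\zeta>0$ be a small constant. Let $X$ be a $d\times b$ matrix with independent standard Gaussian entries and columns $x_i$, and put $Y=X/\sqrt{\zeta d}$. For a set $T$ of $s$ columns, we write
$$W_T=(X_TX_T^\top+\zeta dI)^{-1},\qquad m_s=\mathbb E\tr W_T.$$
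We have $\tr W_T\leqslant1/\zeta$ and
\begin{equation}\label{eqtrace}
\sum_{i\in T}x_i^\top W_Tx_i=d-\zeta d\tr W_T.
\end{equation}
For $i\notin T$, the squared distance from the $i$th column of $B_0$ to $\spn(B_0)_T$ equals
$$1+\min_v\left(\frac{\|x_i-X_Tv\|^2}{\zeta d}+\|v\|^2\right)=1+x_i^\top W_Tx_i.$$
Summing over $i\notin T$ and using~\eqref{eqtrace}, we get
\begin{equation}\label{eqdist}
\dist(B_0,\spn(B_0)_T)^2\geqslant b-s-d+\tr(W_TXX^\top).
\end{equation}
Since $\mathbb E\|XX^\top/b-I\|^2=d(d+1)/b\to0$, the least eigenvalue of $XX^\top$ is $(1-o(1))b$ with probability tending to one as $d\to\infty$.

The function $X_T\mapsto\tr W_T$ has gradient $-2W_T^2X_T$. This matrix has at most $d$ singular values, each at most $2(\zeta d)^{-3/2}$, so the function is Lipschitz with constant $\lambda=2\zeta^{-3/2}/d$. A $\lambda$-Lipschitz function of independent standard Gaussian variables falls more than $u$ below its mean with probability at most $\exp(-u^2/(2\lambda^2))$, see~\cite[Theorem~5.6]{BLM}. For $u=d^{-1/4}$, this bound is $\exp(-\zeta^3d^{3/2}/8)$, while there are only $\exp(O(d\log d))$ sets $T$ of size at most $\beta^2d$. By~\eqref{eqdist}, some $X$ therefore satisfies
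\begin{equation}\label{eqms}
\delta_s(B_0)^2\geqslant b\left(1+m_s-o(1)\right)\qquad\text{uniformly in }s\leqslant\beta^2d.
\end{equation}

It remains to estimate $y=1+m_s$. Let $|T|=s+1$ and $i\in T$. By the Sherman--Morrison formula, $x_i^\top W_Tx_i=\nu/(1+\nu)$, where $\nu=x_i^\top W_{T\setminus\{i\}}x_i$ has mean $m_s$. We take expectations in~\eqref{eqtrace}. Jensen's inequality and the bound $m_{s+1}\leqslant m_s\leqslant y$ give
$$(s+1)\left(1-1/y\right)\geqslant d(1-\zeta y).$$
If $y\geqslant\psi(0)$, then $y\geqslant\psi(s/d)$. Otherwise, assuming $\zeta\psi(0)<1$, we see that
$$x=\frac{s+1}{d\,(1-\zeta\psi(0))}$$
satisfies $x(1-1/y)\geqslant1$. Hence $x>1$ and $y\geqslant x/(x-1)\geqslant\psi(x)$. For small $\zeta$ and large $d$, we have $\psi(x)\geqslant\psi(s/d)-\ep/2$ for all $s\leqslant\beta^2d$. Together with~\eqref{eqms}, this proves the lemma.
\end{proof}

We reduce from \textit{label cover}. An instance is a bipartite graph $(V,E)$, possibly with parallel edges but without isolated vertices, together with a set of \textit{allowed pairs} in $\Sigma\times\Sigma$ for each edge. A labeling $V\to\Sigma$ satisfies an edge if it gives an allowed pair to its ends. By the PCP theorem~(\cite{ALMSS}) and the parallel repetition theorem~(\cite{Raz}), for every $\rho>0$ there is a finite $\Sigma$ for which it is NP-hard to distinguish instances where some labeling satisfies all the edges from instances where every labeling satisfies at most $\rho|E|$ edges.

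\begin{proof}[Proof of Theorem~\ref{throver}]
Choose $\ep\in(0,1/2)$, with $1/\ep$ an integer, so small that
$$\omega=\frac{(1-2\ep)\beta^2-(1+2\ep)\beta}{(\beta-1)^2}-\ep>\gamma^2.$$
This is possible because $\omega\to\beta/(\beta-1)$ as $\ep\to0$. Fix $d,b,B_0$ as in Lemma~\ref{lemrand}, with $\ep d$ an integer. They do not depend on the input, so our reduction is deterministic. Put $\Lambda=4\beta/\ep^2$ and $\rho=\ep/\Lambda^2$. Given a label cover instance with $m$ edges, we set
$$u_v=\ep d\deg v,\qquad k=dm+\sum_{v\in V}u_v=(1+2\ep)dm.$$

Let $B$ be block diagonal, with one copy of $B_0$ for each edge. The matrix $F$ has no rows. The rows of $Z$ are divided into \textit{blocks} $(v,a)\in V\times\Sigma$, and the block $(v,a)$ has $u_v$ rows. The columns of $Z$ and $H$ are of two kinds.

\noindent (1) For each $(v,a)$, there are $u_v$ columns which \textit{touch} the block $(v,a)$. They are zero in $H$.

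\noindent (2) For each edge $e=vw$ and each allowed pair $(a,a')$, there are $d$ columns which touch the blocks $(v,a)$ and $(w,a')$. In $H$, they are the unit vectors corresponding to the first $d$ rows of the $e$th copy of $B_0$.

\noindent We number all these columns. The $\nu$th column of $Z$ equals $(1,\nu,\ldots,\nu^{u_v-1})$ in each block $(v,a)$ that it touches, and it is zero elsewhere. Thus any $u_v$ columns touching $(v,a)$ restrict to a basis of this block.

Suppose that a labeling satisfies all the edges, and let $S$ consist of the $k$ columns that correspond to its labels and pairs of labels. In $Z_S$, every column of the second kind is a combination of columns of the first kind. So $\LL(S)$ contains the first $d$ unit vectors of every copy of $B_0$, and $\mu_k^2\leqslant bm$.

Now suppose that every labeling satisfies at most $\rho m$ edges, and let $|S|+|T|\leqslant\beta k$. Call a label $a$ \textit{active} at $v$ if more than $u_v$ columns of $S$ touch $(v,a)$, and let $n_v$ be the number of such labels. Then
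$$\ep d\sum_{vw\in E}(n_v+n_w)=\sum_{v\in V}n_vu_v\leqslant2|S|\leqslant4\beta dm,$$
so at most $\ep m$ edges have $n_v+n_w>\Lambda$. Give each vertex a uniformly random active label, or any label if it has none. An edge that has $n_v+n_w\leqslant\Lambda$ and an allowed pair of active labels is satisfied with probability at least $\Lambda^{-2}$, so there are at most $\rho\Lambda^2m=\ep m$ such edges. Hence the set $E'$ of edges with no allowed pair of active labels has size at least $(1-2\ep)m$.

If $a$ is not active at $v$, then the columns of $Z_S$ touching $(v,a)$ are independent on this block, so every vector of $\ker Z_S$ vanishes at these columns. Consequently, $\LL(S)$ vanishes on the rows of the $e$th copy of $B_0$ for every $e\in E'$. Let $s_e$ be the number of columns of $T$ in that copy, so $\sum s_e\leqslant\beta(1+2\ep)dm$. Lemma~\ref{lemrand} gives
$$\dist\left(B,\LL(S)+\spn B_T\right)^2\geqslant\sum_{e\in E'}\delta_{s_e}(B_0)^2\geqslant b\sum_{e\in E'}\left(\psi(s_e/d)-\ep\right)\geqslant\omega bm.$$
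Thus $\mu_{\lfloor\beta k\rfloor}^2\geqslant\omega bm$. To finish, we apply Lemma~\ref{lemred} with a constant $\xi$ such that $(1+2\gamma)\xi<\sqrt\omega-\gamma$, and we take a rational $\tau$ between $\sqrt{bm}+\xi$ and $\sqrt{bm}+2\xi$.
\end{proof}

All the results of Section~2 are now proved, and the lower bounds in Theorems~\ref{thrmain} and~\ref{thrETH} hold in every Schatten norm. We have not determined the best factor when the number of additional columns is positive but $o(k)$ or grows faster than $k$, nor the best factor for the spectral norm when $k$ is comparable with $c$. Also, the entries of our matrices have polynomial bit length but can be exponentially large. It would be interesting to know whether the same thresholds hold for integer matrices with polynomially bounded entries.

\end{document}
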